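\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Cn}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cconv}{\overline{\operatorname{conv}}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
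\newcommand{\Var}{\operatorname{Var}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A decomposition theorem for log-concave processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We extend the Bernoulli decomposition theorem, in its convex hull form, to
every centered log-concave random vector $X$. Neither independence nor
unconditionality is assumed. For each bounded set $T$ we find vectors $u_k$
in the linear span of $T-T$ such that $T-T\subset\cconv\{\pm u_k\}$ and
$\norm{X_{u_k}}_{\log(e+k)}\le C\,\E\sup_{s,t\in T}(X_t-X_s)$, where $C$ is
universal. The condition on the span strengthens the theorem already for
Bernoulli processes. As a consequence, domination of one-dimensional moments
by a log-concave vector or a Rademacher sum implies domination of the moments
of every norm. The proof combines a construction of nets with a convexity
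property of relative entropy. Together they improve a dimension-dependent
constant until it becomes universal.
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$. For $t\in\R^d$ and a nonempty bounded
set $T\subset\R^d$, put
\[
 X_t=\ip tX,\qquad b_X(T)=\E\sup_{s,t\in T}(X_t-X_s).
\]
We call $X$ \emph{log-concave} if it has a log-concave density on some affine
subspace. For independent symmetric signs $(\eps_i)$ and $T\subset\ell^2$, we
write $b(T)=\E\sup_{t\in T}\sum_it_i\eps_i$, interpreted through finite
subsets of $T$.

The Bernoulli decomposition theorem of Bednorz and Lata{\l}a~\cite{BL} says
that if $b(T)<\infty$, then
\begin{equation}\label{eq:BL}
 T\subset T_1+T_2,\qquad \sup_{x\in T_1}\norm x_1+\gamma_2(T_2)\le Cb(T)
\end{equation}
for some $T_1,T_2\subset\ell^2$, where $\gamma_2$ is Talagrand's
functional~\cite{Tal}. Shorter proofs are due to Bednorz, Martynek and
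Meller~\cite{BMM} and to Liu and Zadik~\cite{LZ}. The theorem has an
equivalent form that does not refer to coordinates: $T-T$ lies in the closed
convex hull of a sequence whose $k$th term has moment of order $\log(e+k)$ at
most $Cb(T)$. One implication is~\cite[Corollary~1.2]{BL}, and the other is
recalled in Section~\ref{sec:main}. We prove this form for all log-concave
vectors.

\begin{theorem}[Log-concave decomposition]\label{thm:main}
Let $X$ be a centered log-concave vector in $\R^d$ and let $T\subset\R^d$ be
nonempty and bounded. There are $u_1,u_2,\ldots\in\spn(T-T)$ such that
\begin{equation}\label{eq:main}
 T-T\subset\cconv\{\pm u_k:k\ge1\},\qquad
 \norm{X_{u_k}}_{\log(e+k)}\le Cb_X(T)\quad(k\ge1),
\end{equation}
where $C$ is a universal constant.
\end{theorem}

Conversely, Markov's inequality and a union bound give
$b_X(T)\le C\sup_k\norm{X_{u_k}}_{\log(e+k)}$ whenever the inclusion
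in~\eqref{eq:main} holds. The theorem therefore determines $b_X(T)$ up to a
universal factor.

Lata{\l}a~\cite{LatHull} asked for which independent coordinates such a
convex hull description is valid. It holds under two-sided regularity of
moments~\cite{LT}. Hu, Wang and Wu~\cite{HWW} recently proved it for all
independent symmetric variables with log-concave tails, and it can fail for
log-convex tails~\cite{HW}. For dependent coordinates, the closest results
known to us are the Sudakov minoration for unconditional log-concave
vectors~\cite{BMMS} and Zhang's comparison of weak and strong moments for all
log-concave vectors~\cite{Zhang}.

For Bernoulli processes, the vectors in~\cite[Corollary~1.2]{BL} are built
from the two components in~\eqref{eq:BL} and need not lie in the span of
$T-T$. Theorem~\ref{thm:main} lets us choose them there.

\begin{corollary}\label{cor:bernoulli}
Let $T\subset\ell^2$ be nonempty with $b(T)<\infty$. The closed linear span
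of $T-T$ contains vectors $u_k$ such that
\[
 T-T\subset\cconv\{\pm u_k:k\ge1\},\qquad
 \Big\lVert\sum_iu_{k,i}\eps_i\Big\rVert_{\log(e+k)}\le Cb(T).
\]
In particular, \eqref{eq:BL} holds.
\end{corollary}

The construction also gives a comparison principle.

\begin{corollary}\label{cor:domination}
Let $X$ be a centered log-concave vector or a Rademacher sum
$\sum_{i\le m}\eps_ix_i$ in $\R^d$. Let $Y$ be any random vector with
$\norm{Y_u}_q\le\norm{X_u}_q$ for all $u\in\R^d$ and $q\ge1$. Then, for every
norm on $\R^d$ and every $p\ge1$,
\[
 (\E\norm Y^p)^{1/p}\le C\Big(\E\norm X+\sup_{\norm u_*\le1}\norm{Y_u}_p\Big).
\]
In particular, $(\E\norm Y^p)^{1/p}\le C(\E\norm X^p)^{1/p}$.
\end{corollary}

For Rademacher sums this is the moment form of Oleszkiewicz's question on
weak tail domination; see~\cite{LatWeak}. For log-concave $X$, the case $Y=X$
is Lata{\l}a's conjecture on weak and strong moments, first proved
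in~\cite{Zhang}. We do not use that result.

The proof rests on a translation property: a convex set of measure $e^{-p}$,
once dilated by a factor $\kappa$, can be moved in the directions of the
$L^p$ centroid body at entropy cost $2p$. From this property we construct
nets and obtain~\eqref{eq:main} with constant $C\kappa^2$. The nets in turn
show that any two convex sets of measure $e^{-p}$ overlap substantially after
a translation and a dilation by $C\kappa^4$. Finally, a convexity property of
entropy in the logarithm of the dilation gives the translation property
again, now with constant $C\sqrt\kappa$. In fixed dimension one can start
from a finite $\kappa$, so iteration makes the constant universal.

Several ingredients come from earlier work. The tensor computation and the
density argument in Lemma~\ref{lem:tensor} follow the method of OpenAI's
preprint on the logarithmic Brunn--Minkowski conjecture~\cite{OpenAI}; a
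centered version of that inequality is the subject of~\cite{LSX}. We claim no
novelty for this lemma, and we prove it so that nothing below depends on
those preprints. Proposition~\ref{prop:convex} is a relative of the
(B)-inequality~\cite{CFM}. Posterior distributions in an additive channel
were used for Bernoulli processes in~\cite{LZ}. The regularized functionals
and geometric weights of Section~\ref{sec:construction} are inspired by van
Handel's interpolation method~\cite{vH}.

The letter $C$ denotes a universal constant whose value may vary. We write
$h_T(x)=\sup_{t\in T}\ip tx$ for the support function and $H(\rho\,|\,\nu)$
for relative entropy.

\section{A deterministic convex hull criterion}\label{sec:criterion}

The inclusion in~\eqref{eq:main} will come from finite families of affine
functions, each of which dominates the next on a prescribed convex body.

\begin{lemma}[Hull criterion]\label{lem:criterion}
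Let $T\subset\R^d$ be compact and convex, and let $\lambda,B>0$. For $n\ge0$,
let $Z^n$ be an origin-symmetric convex body, let $\Phi_n:T\to[0,B]$, and let
$\Cn_n\subset T$ be finite and nonempty. Suppose that $\bigcup_n\Cn_n$ is
dense in $T$ and that
\begin{equation}\label{eq:sandwich}
 \max_{c\in\Cn_n}\big(\Phi_n(c)+\ip cy\big)\ge\Phi_{n+1}(t)+\ip ty
 \qquad(t\in T,\ y\in\lambda Z^n,\ n\ge0).
\end{equation}
Then there are sets $U_n\subset\spn(T-T)$ with $|U_n|\le|\Cn_{n+1}|$ and
$h_{Z^n}\le1$ on $U_n$ such that
\[
 T\subset\conv\Cn_0+\frac B\lambda\,\mathcal U,\qquad
 \mathcal U=\cconv\Big(\{0\}\cup\bigcup_nU_n\Big).
\]
\end{lemma}

\begin{proof}
Fix $t\in\Cn_{n+1}$. By~\eqref{eq:sandwich} and the minimax theorem, there is
a probability vector $(\alpha_c)_{c\in\Cn_n}$ such that, with
$\bar c=\sum_c\alpha_cc$,
\[
 \lambda h_{Z^n}(t-\bar c)\le\sum_c\alpha_c\Phi_n(c)-\Phi_{n+1}(t).
\]
If $t\ne\bar c$, put $(t-\bar c)/h_{Z^n}(t-\bar c)$ in $U_n$. Induction on
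$n$ shows that every $t\in\Cn_n$ belongs to
$\conv\Cn_0+\lambda^{-1}(B-\Phi_n(t))\,\mathcal U$. The conclusion follows by
taking closures.
\end{proof}

\section{Log-concave estimates}\label{sec:estimates}

Until Section~\ref{sec:main}, the law of $X$ is $\nu=e^{-W}dx$, where $W$ is
even, convex and smooth, with bounded Hessian. No universal constant depends
on the bound for the Hessian. For $p\ge1$, the centroid body
\[
 Z_p=\{y\in\R^d:\ip uy\le\norm{X_u}_p\text{ for all }u\}
\]
has support function $u\mapsto\norm{X_u}_p$. We use the standard moment
comparison for log-concave variables (see~\cite{BGVV}):
\begin{equation}\label{eq:moments}
 \norm{X_u}_p\le\norm{X_u}_q\le C\frac qp\norm{X_u}_p\qquad(q\ge p\ge1).
\end{equation}
Together with the Paley--Zygmund inequality, it gives a universal $\beta\ge4$
such that
\begin{equation}\label{eq:PZ}
 \Prob\{X_u\ge\tfrac12\norm{X_u}_p\}\ge e^{-\beta p}.
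\end{equation}
By H\"older's inequality, if $\nu(K)\ge e^{-p}$, then the normalized
restriction $\nu_K$ has its barycenter in $eZ_p$.

We also need a union bound. Let $p_n=40^np$, and suppose that
$|U_n|\le e^{1500p_n}$ and $\norm{X_u}_{p_n}\le1$ for $u\in U_n$. If
$\norm{Y_u}_q\le\norm{X_u}_q$ for all $u$ and $q$, then~\eqref{eq:moments}
and Markov's inequality with exponent $2000p_n$ give
\begin{equation}\label{eq:union}
 \Prob\Big\{\sup_n\max_{u\in U_n}|Y_u|>Ca\Big\}\le(ea)^{-2p}\qquad(a\ge1).
\end{equation}

\subsection{Moment coordinates}

In this subsection $\E$ denotes integration against a centered probability
measure $\mu=e^{-V}dx$, where $V$ is smooth and
$cI\le\nabla^2V\le c^{-1}I$ for some $c>0$. For a smooth compactly supported
vector field $v$, put $\delta v=\ip{\nabla V}v-\operatorname{div}v$.
Integration by parts gives, for smooth $\phi$,
\begin{equation}\label{eq:bochner}
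 \E\,\phi\,\delta v=\E\ip{\nabla\phi}v,\qquad
 \E(\delta v)^2=\E\big[\nabla^2V(v,v)+\tr((\nabla v)^2)\big].
\end{equation}

We use two published results. First, there is a convex function $\varphi$
such that $\nabla\varphi$ pushes the probability measure $e^{-\varphi}dz$
forward to $\mu$~\cite{CK}, and it satisfies $\nabla^2\varphi\le c^{-1}I$;
see~\cite{Klartag} and~\cite[Corollary~2.4 and its proof]{Fathi}. By interior
regularity for the Monge--Amp\`ere equation~\cite{Figalli}, $\varphi$ is
smooth and $\nabla\varphi$ is a diffeomorphism of $\R^d$. Second, on a
complete Riemannian manifold with a smooth positive density, every power of
the weighted Laplacian is essentially self-adjoint on
$C_c^\infty$~\cite{Chernoff}.

\begin{lemma}\label{lem:tensor}
There is a linear space $\mathcal V$ of smooth compactly supported vector
fields with $\E v=0$ that has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
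\item The space $\delta\mathcal V$ is dense in the orthogonal complement of
the affine functions in $L^2(\mu)$.
\item If $v\in\mathcal V$, $a\in\R$, and $f$ is smooth with
$0\le\nabla^2f\le\nabla^2V$, then
\begin{equation}\label{eq:tensor}
 \E\big[a^2\ip{\nabla f}x-2a\ip{\nabla f}v+\tr((\nabla v)^2)\big]\ge0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $z$ and $x=\nabla\varphi(z)$ simultaneously, and sum over
repeated indices. Write $\partial_i=\partial/\partial z^i$,
$\partial^i=\partial/\partial x_i$, $g_{ij}=\partial_i\partial_j\varphi$ and
$\varphi_{ijk}=\partial_kg_{ij}$, and let $(g^{ij})=g^{-1}$. Thus
$\partial_i=g_{ij}\partial^j$. Put $V^i=\partial^iV$ and
$V^{ij}=\partial^i\partial^jV$. In $L^2(\mu)$, the adjoints of $\partial_i$
and $\partial^i$ are $x_i-\partial_i$ and $V^i-\partial^i$.

Differentiating the transport equation $\log\det g=V(x)-\varphi(z)$ gives
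\begin{equation}\label{eq:stein}
 (V^j-\partial^j)g_{ij}=x_i.
\end{equation}
Hence the symmetric operator $A=(V^i-\partial^i)\partial_i$ can be written as
\[
 A=-g^{ab}\partial_a\partial_b+V^a\partial_a
  =-g_{ab}\partial^a\partial^b+x_a\partial^a,
\]
and $Ax_i=x_i$. Applying $\partial_j$ to the last identity yields
\begin{equation}\label{eq:second}
 g_{ij}=Ag_{ij}+g^{ac}g^{bd}\varphi_{abi}\varphi_{cdj}+g_{ia}V^{ab}g_{bj}.
\end{equation}

Let $\mathcal V$ consist of the fields $v_i=\partial_i(A-1)u$ with
$u\in C_c^\infty$. Then $\delta v=A(A-1)u$ and $\E v_i=\E\,x_i(A-1)u=0$.
Put
\[
 Q^{ab}=\partial^a\partial^bu,\qquad P^{abc}=\partial^cQ^{ab},\qquad
 q^a=(x_b-\partial_b)Q^{ab}.
\]
Differentiation, the symmetry of $P$, and~\eqref{eq:stein} give
\begin{equation}\label{eq:v}
 v_i=g_{ia}q^a-\varphi_{iab}Q^{ab}=(V^j-\partial^j)(g_{ia}Q^{ab}g_{bj}).
\end{equation}
Consequently
\begin{equation}\label{eq:pairings}
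 \E\ip{\nabla f}v=\E\tr(gQg\nabla^2f),\qquad
 \E\ip{\nabla f}x=\E\tr(g\nabla^2f).
\end{equation}
The second identity follows from~\eqref{eq:stein} by a cutoff, since $g$ and
$\nabla^2f$ are bounded.

We claim that
\begin{equation}\label{eq:claim}
 \Theta:=\E\tr(g\nabla^2V\,gQgQ)\le\E\tr((\nabla v)^2).
\end{equation}
Put $\Sigma=\E\,Q^{ij}\partial_jv_i$. Integrate by parts, using the first
formula in~\eqref{eq:v} and the identity
$\partial_jq^a=g_{jb}Q^{ab}+(x_b-\partial_b)\partial_jQ^{ab}$:
\begin{align*}
 \Sigma=\E\,q^iv_i
 &=\E\big[Q^{ij}\partial_j(g_{ia}q^a)-q^i\varphi_{iab}Q^{ab}\big]
  =\E\,Q^{ij}g_{ia}\partial_jq^a\\
 &=\E\big[\tr(gQgQ)+\partial_b(Q^{ij}g_{ia})\,\partial_jQ^{ab}\big].
\end{align*}
Next multiply~\eqref{eq:second} by $(QgQ)^{ij}$ and use
\[
 \E\,(QgQ)^{ij}Ag_{ij}=\E\,g^{kl}\varphi_{ijk}\,\partial_l(QgQ)^{ij}.
\]
All integrands are invariant under dual linear changes of $z$ and $x$. We may
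therefore evaluate them at each point in a basis in which $g=I$ and $Q$ is
diagonal, with entries $r_i$. With sums over all indices, we obtain
\begin{align*}
 \Sigma&=\E\Big[\sum r_i^2+\sum(P^{ijk})^2+\sum r_i\varphi_{ijk}P^{ijk}\Big],\\
 \Theta&=\E\Big[\sum r_i^2-2\sum r_i\varphi_{ijk}P^{ijk}
                -\sum(r_i^2+r_ir_j)\varphi_{ijk}^2\Big].
\end{align*}
The matrix $(\partial_jv_i)$ is symmetric, so in the same basis
\[
 \tr((\nabla v)^2)=\sum(\partial_jv_i)^2\ge2Q^{ij}\partial_jv_i-\sum r_i^2.
\]
Put $\bar r=(r_i+r_j+r_k)/3$. Symmetrization in $i,j,k$ replaces $r_i$ by
$\bar r$ and replaces $r_i^2+r_ir_j$ by
$\frac16(r_i^2+r_j^2+r_k^2)+\frac32\bar r^2\ge2\bar r^2$. Hence
\[
 \E\tr((\nabla v)^2)-\Theta\ge2\Sigma-\E\sum r_i^2-\Theta
 \ge2\,\E\sum\big(P^{ijk}+\bar r\varphi_{ijk}\big)^2\ge0.
\]
This proves~\eqref{eq:claim}.

Let $\tilde Q=g^{1/2}Qg^{1/2}$ and $\tilde F=g^{1/2}\nabla^2f\,g^{1/2}$.
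Since $\nabla^2f\le\nabla^2V$, we have $\E\tr(\tilde F\tilde Q^2)\le\Theta$.
By~\eqref{eq:pairings} and~\eqref{eq:claim}, the left side
of~\eqref{eq:tensor} is at least $\E\tr(\tilde F(aI-\tilde Q)^2)\ge0$. This
proves~(ii).

Affine functions are orthogonal to $\delta\mathcal V$
by~\eqref{eq:bochner}. Conversely, let $\phi\in L^2(\mu)$ be orthogonal to
$\delta\mathcal V$. The operator $A$ is the weighted Laplacian of the metric
$g^{ij}dx_idx_j$, which is complete because $g$ is bounded. Thus $C_c^\infty$
is a core for $A^2$, and hence for $A(A-1)$. It follows that $A(A-1)\phi=0$,
and that there are $u_k\in C_c^\infty$ with $u_k\to\phi$ and
$A(A-1)u_k\to0$ in $L^2(\mu)$. The first identity in~\eqref{eq:pairings} does
not require convexity, and it gives
\[
 \E\tr\big((g\nabla^2u_k)^2\big)=\E\,u_kA(A-1)u_k\longrightarrow0.
\]
So the distributional Hessian of $\phi$ vanishes, which proves~(i).
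\end{proof}

\subsection{Interpolating dilations}

For a compact convex set $K$ containing the origin, $m\in\R^d$ and $r>0$,
define
\[
 I_K(m,r)=\inf\Big\{H(\rho\,|\,\nu):
     \int x\,d\rho=m,\ \rho(m+rK)=1\Big\}.
\]
This quantity is nonincreasing in $r$. When it is finite, the infimum is
attained, by compactness and lower semicontinuity. The set $K$ need not be
symmetric.

\begin{proposition}\label{prop:convex}
The function $(m,s)\mapsto I_K(m,e^s)$ is convex on $\R^d\times\R$.
\end{proposition}

\begin{proof}
Let $W_k=W+|x|^2/k$. Let $f_k$ be the convolution of $k\dist(\cdot,K)^2$ with
an even mollifier supported in the ball of radius $1/k$. Then $f_k$ is smooth
and convex, has bounded Hessian, and satisfies
$0\le f_k-k\dist(\cdot,K)^2\le1/k$. Define
\[
 \Xi_k(m,s)=\min_\rho\int
   \big[\log\rho(x)+W_k(x+m)+f_k(e^{-s}x)\big]\rho(x)\,dx,
\]
where $\rho$ ranges over centered probability densities. By the Gibbs
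variational principle, $\Xi_k=-\log\int e^{-V}dx$ with
\[
 V(x)=W_k(x+m)+F(x)-\ip\xi x,\qquad F(x)=f_k(e^{-s}x).
\]
Here $\xi=\xi(m,s)$ is the unique vector for which $\mu\propto e^{-V}dx$ is
centered. It is a $C^2$ function by the implicit function theorem.

Let $(m,s)$ move along a line, and denote derivatives along it by dots. Then
$\ddot\Xi_k=\E\ddot V-\Var\dot V$, with integrals taken against $\mu$. Since
$\mu$ stays centered, $\dot V$ is uncorrelated with every linear function.
Lemma~\ref{lem:tensor}(i) therefore gives
\[
 \Var\dot V=\sup_{v\in\mathcal V}
    \big[-2\,\E\,\dot V\delta v-\E(\delta v)^2\big].
\]
We have
\begin{align*}
 \nabla\dot V&=\nabla^2W_k\,\dot m-\dot s\,(\nabla F+\nabla^2F\,x)-\dot\xi,\\
 \ddot V&=\nabla^2W_k(\dot m,\dot m)
   +\dot s^2\big(\ip{\nabla F}x+\nabla^2F(x,x)\big)-\ip{\ddot\xi}x.
\end{align*}
The terms containing $\dot\xi$ and $\ddot\xi$ drop out because
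$\E v=\E x=0$. By~\eqref{eq:bochner},
\begin{multline*}
 \ddot\Xi_k=\inf_{v\in\mathcal V}\E\Big[
  \nabla^2W_k(\dot m+v,\dot m+v)+\nabla^2F(v-\dot sx,v-\dot sx)\\
  +\dot s^2\ip{\nabla F}x-2\dot s\ip{\nabla F}v+\tr((\nabla v)^2)\Big].
\end{multline*}
This is nonnegative by~\eqref{eq:tensor}, so $\Xi_k$ is convex.

Now let $(m,s)=(1-\tau)(m_0,s_0)+\tau(m_1,s_1)$, and suppose that
$a_i=I_K(m_i,e^{s_i})$ is finite for $i=0,1$. Testing with translates of the
minimizing measures gives $\Xi_k(m_i,s_i)\le a_i+o(1)$. By convexity, there
are probability measures $\rho_k$ with barycenter $m$ such that
\[
 H(\rho_k\,|\,\nu)+k\int\dist(e^{-s}(x-m),K)^2\,d\rho_k
 \le(1-\tau)a_0+\tau a_1+o(1).
\]
Their second moments are bounded. A subsequential weak limit thus has
barycenter $m$, is supported in $m+e^sK$, and has relative entropy at most
$(1-\tau)a_0+\tau a_1$.
\end{proof}

\section{Translations and subdivisions}\label{sec:translations}

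Let $\K_p$ be the family of compact convex sets $K$ with $\nu(K)\ge e^{-p}$.
For $R,\kappa\ge1$, consider the following properties of $\nu$.
\begin{description}[leftmargin=3.4em,labelwidth=2.9em]
\item[$\mathrm O(R)$] For every $p\ge1$, every $K\in\K_p$, and every closed
convex set $L$ with $\nu(L)\ge e^{-p}$, there is $x\in\R^d$ such that
$\nu(L\cap(x+RK))\ge e^{-4p}$.
\item[$\mathrm S(\kappa)$] For every $p\ge1$ and $K\in\K_p$, there are
$z\in K$ and $a\in\R^d$ with the following property. For each $y\in Z_p$
there is a $K$-valued random vector $\zeta$ with mean $z$ such that the law
$\rho$ of $a+y/\kappa+\kappa(\zeta-z)$ satisfies $H(\rho\,|\,\nu)\le2p$.
\end{description}
Each property becomes weaker as its parameter increases.

\subsection{From overlaps to translations}

\begin{lemma}\label{lem:OS}
Property $\mathrm O(R)$ implies $\mathrm S(CR^{1/8})$.
\end{lemma}

\begin{proof}
Let $K\in\K_p$, and let $b$ be the barycenter of $\nu_K$. We first find a
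large symmetric set. Apply $\mathrm O(R)$ with $L=-K$. Since $-K$ lies in a
translate of $-RK$, there are $x,x'$ such that
\[
 K_1=(x+RK)\cap(x'-RK)\in\K_{4p}.
\]
With $z_0=(x'-x)/(2R)$, the set $K_1$ is a translate of $RK_0$, where
$K_0=(K-z_0)\cap(z_0-K)$. As $K_0$ is nonempty, convex and symmetric, it
contains the origin, so $z_0\in K$. Put $z=(b+z_0)/2$ and $K'=K-z$.
Convexity gives
\[
 K-b\subset2K',\qquad K_0\subset K-z_0\subset2K'.
\]
Testing with $\nu_K$, we get $I_{K'}(b,2)\le p$.

Next fix $u\in\R^d$. By~\eqref{eq:PZ}, we may apply $\mathrm O(R)$ at level
$\beta p$ to $K_1$ and the half-space
$\{x:\ip ux\ge\frac12\norm{X_u}_p\}$. This gives a convex subset $E$ of the
half-space that lies in a translate of $R^2K_0$ and has
$\nu(E)\ge e^{-4\beta p}$. If $m$ is the barycenter of $\nu_E$, then
$E-m\subset2R^2K_0\subset4R^2K'$. Thus the set
\[
 \{m:I_{K'}(m,4R^2)\le4\beta p\}
\]
has support function at least $\frac12\norm{X_u}_p$. It is convex by
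Proposition~\ref{prop:convex}. Hence its closure contains $\frac12Z_p$, and
the set itself contains $\frac14Z_p$.

Apply Proposition~\ref{prop:convex} again, with weight
$\tau=1/(4\beta)\le1/16$. Since $2^{1-\tau}(4R^2)^\tau\le4R^{1/8}$, we obtain
\[
 I_{K'}\big((1-\tau)b+\tau y/4,\ 4R^{1/8}\big)\le p+4\beta\tau p=2p
 \qquad(y\in Z_p).
\]
This gives $\mathrm S(\kappa)$ with $a=(1-\tau)b$ and
$\kappa=4\tau^{-1}R^{1/8}$.
\end{proof}

\subsection{Subdividing a finite family}

Fix points $\theta_1,\ldots,\theta_N\in\R^d$ and real numbers
$a_1,\ldots,a_N$. For a probability vector $\pi$ on $\{1,\ldots,N\}$, write
$\theta_\pi=\sum_j\pi_j\theta_j$ and $a_\pi=\sum_j\pi_ja_j$. Put
\[
 \Delta(\pi)=\sum_j\pi_j\log(N\pi_j)\ge0,\qquad
 f_\pi(x)=\max_j\big(\ip{\theta_j-\theta_\pi}x+a_j-a_\pi\big)\ge0.
\]
For a family $y=(y_j)_{j\le N}$ in $\R^d$, define
\[
 \Gamma(\pi,y)=\sum_j\pi_j\ip{\theta_j-\theta_\pi}{y_j}
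 =\frac12\sum_{i,j}\pi_i\pi_j\ip{\theta_i-\theta_j}{y_i-y_j}.
\]
We call $y$ \emph{monotone} if $\ip{\theta_i-\theta_j}{y_i-y_j}\ge0$ for all
$i,j$.

\begin{lemma}[Subdivision]\label{lem:subdivision}
Assume $\mathrm S(\kappa)$. Let $q\ge1$, suppose that
$\nu\{f_\pi\le\gamma\}>e^{-q}$, and let $y$ be a monotone family in $Z_q$.
Then there is a probability vector $\pi'$ with
\[
 \Gamma(\pi',y)\le3\kappa^2\gamma,\qquad \Delta(\pi')\le3\Delta(\pi)+6q.
\]
\end{lemma}

\begin{proof}
Choose $K\in\K_q$ on which $f_\pi\le\gamma$. Let $J$ have law $\pi$. Given
$J=j$, let $\zeta$ be the vector that $\mathrm S(\kappa)$ provides for $y_j$.
Put
\[
 \Omega=a+y_J/\kappa+\kappa(\zeta-z),
\]
and let $\pi'$ be the conditional law of $J$ given $\Omega$. The mutual
information of $J$ and $\Omega$ is at most the average relative entropy of
the conditional laws of $\Omega$ with respect to $\nu$. Therefore
$\E\Delta(\pi')\le\Delta(\pi)+2q$.

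Since $\theta_{\pi'}=\E(\theta_J\,|\,\Omega)$, the vector
$\theta_J-\theta_{\pi'}$ is centered and uncorrelated with $\Omega$. Also
$\E(\zeta\,|\,J)=z$. Hence
\[
 \E\Gamma(\pi',y)=\E\ip{\theta_J-\theta_{\pi'}}{y_J}
 =\kappa^2\,\E\ip{\theta_{\pi'}-\theta_J}\zeta
 =\kappa^2\,\E\ip{\theta_{\pi'}-\theta_\pi}\zeta.
\]
The last inner product is at most $f_\pi(\zeta)+a_\pi-a_{\pi'}$, and
$\E a_{\pi'}=a_\pi$. Thus $\E\Gamma(\pi',y)\le\kappa^2\gamma$. Both
$\Gamma(\pi',y)$ and $\Delta(\pi')$ are nonnegative, so Markov's inequality
gives a realization of $\pi'$ that satisfies both bounds.
\end{proof}

\section{The construction of nets}\label{sec:construction}

Fix $p\ge1$ and a compact convex set $T\subset\R^d$. Put $p_n=40^np$ and
\begin{equation}\label{eq:G}
 G_n(t)=\min_{\rho\le e^{p_n}\nu}\int\big(h_T(x)-\ip tx\big)\,d\rho(x)
 \qquad(t\in T),
\end{equation}
where $\rho$ ranges over probability measures. The functions $G_n$ are
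nonnegative, concave and continuous, and they decrease with $n$.

\begin{proposition}\label{prop:nets}
Assume $\mathrm S(\kappa)$, and suppose that $G_0\le D$ on $T$, where $D>0$.
There are sets $\Cn_0\subset T$ and $U_n\subset\spn(T-T)$, $n\ge0$, with
\[
 |\Cn_0|\le e^{35p},\qquad |U_n|\le e^{1400p_n},\qquad
 \norm{X_u}_{p_n}\le1\quad(u\in U_n),
\]
such that
\[
 T\subset\conv\Cn_0+C\kappa^2D\ \cconv\Big(\{0\}\cup\bigcup_nU_n\Big).
\]
\end{proposition}

The rest of this section proves the proposition.

\subsection{The functionals}

Let $\lambda=c_0/\kappa^2$, where the universal constant $c_0>0$ is chosen
in the proof of Lemma~\ref{lem:separated}. For $n\ge0$ and $t\in\R^d$, put
\[
 F_n(t)=\max_{c\in T}\big(G_n(c)-\lambda\norm{X_{c-t}}_{p_n}\big),
\]
and put $F_n=D$ for $n<0$. For $n\ge0$, the function $F_n$ is concave and is
$\lambda$-Lipschitz for the norm $\norm{X_u}_{p_n}$. Its supergradients thus
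lie in $\lambda Z_{p_n}$. On $T$ we have $0\le G_n\le F_n\le F_{n-1}\le D$.
Define
\[
 \Phi_n=2^{-n}D+\frac34\sum_{j\ge0}4^{-j}F_{n-j},\qquad
 \eta_n=\Phi_n-\Phi_{n+1}.
\]
On $T$, these functions satisfy $0\le\Phi_n\le2D$ and
\begin{equation}\label{eq:gaps}
 2^{-n-1}D\le\eta_n<2D,\qquad
 F_m-F_{n+1}\le\tfrac43\,4^{n-m}\eta_n\quad(-1\le m\le n).
\end{equation}

Fix $n\ge0$. For each $y\in\frac\lambda4Z_{p_n}$, choose a maximizer
$\theta(y)$ of $\Phi_{n+1}(t)+\ip ty$ over $t\in T$. We claim that
\begin{equation}\label{eq:stationary}
 F_{n+1}(\theta(y))=G_{n+1}(\theta(y)).
\end{equation}
Indeed, let $c$ attain the maximum defining $F_{n+1}(\theta(y))$, and put
$r=\lambda\norm{X_{c-\theta(y)}}_{p_{n+1}}$. Then
$F_{n+1}(c)\ge G_{n+1}(c)=F_{n+1}(\theta(y))+r$. Replacing $\theta(y)$ by $c$
increases the term $\frac34F_{n+1}$ by at least $3r/4$. It decreases the rest
of $\Phi_{n+1}$ by at most $r/4$, and the linear term by at most $r/4$.
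Maximality forces $r=0$, which proves~\eqref{eq:stationary}.

\subsection{Separated families}

\begin{lemma}\label{lem:separated}
Let $\eta\ge2^{-n-1}D$ and $N=\lceil e^{32p_n}\rceil$. Let
$y_1,\ldots,y_N\in\frac\lambda4Z_{p_n}$, put $\theta_j=\theta(y_j)$, and
suppose that $\eta_n(\theta_j)\le2\eta$ for all $j$. Then
$\ip{\theta_i-\theta_j}{y_i-y_j}\le\eta$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Suppose not. Use the notation of Lemma~\ref{lem:subdivision} with
$a_j=G_{n+1}(\theta_j)=F_{n+1}(\theta_j)$, and put
$\gamma_m(\pi)=G_m(\theta_\pi)-a_\pi$ for $0\le m\le n$.

Let $\rho\le e^{p_m}\nu$ attain the minimum defining $G_m(\theta_\pi)$. Write
\[
 f_\pi(x)=\big(h_T(x)-\ip{\theta_\pi}x-a_\pi\big)
          +\max_j\big(a_j-h_T(x)+\ip{\theta_j}x\big).
\]
The first term has $\rho$-integral $\gamma_m(\pi)$. Partition $\R^d$ into
sets $B_j$ on which the maximum is attained at $j$. If
$\rho(B_j)\ge e^{p_m-p_{n+1}}$, then $\rho$ conditioned on $B_j$ is
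admissible in the definition of $G_{n+1}(\theta_j)$. In this case the
integral of the second term over $B_j$ is nonpositive. Otherwise that
integral is at most $De^{p_m-p_{n+1}}$. Since
$NDe^{p_n-p_{n+1}}\le De^{-6p_n}\le\eta$, we obtain
\[
 \int f_\pi\,d\rho\le\gamma_m(\pi)+\eta.
\]

Suppose now that $\gamma_m(\pi)\le11\cdot4^{n-m}\eta$. Markov's inequality
gives
\[
 \nu\{f_\pi\le24\cdot4^{n-m}\eta\}\ge\tfrac12e^{-p_m}>e^{-2p_m}.
\]
By~\eqref{eq:moments}, $\lambda Z_{p_{m+1}}\subset C\lambda Z_{2p_m}$. Apply
Lemma~\ref{lem:subdivision} with $q=2p_m$ after rescaling, and fix $c_0$
small enough. We conclude that, for every monotone family $w$ in
$\lambda Z_{p_{m+1}}$, there is $\pi'$ with
\begin{equation}\label{eq:step}
 \Gamma(\pi',w)\le\tfrac18\,4^{n-m}\eta,\qquad
 \Delta(\pi')\le3\Delta(\pi)+12p_m.
\end{equation}

We construct probability vectors $\pi^0,\ldots,\pi^n$ such that
\begin{equation}\label{eq:induction}
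 \gamma_m(\pi^m)\le11\cdot4^{n-m}\eta,\qquad \Delta(\pi^m)\le p_m.
\end{equation}
Take $\pi^0$ uniform. By~\eqref{eq:gaps} with $m=-1$, we have
$\gamma_0(\pi^0)\le D-a_{\pi^0}\le\frac{32}3\,4^n\eta$. Given $\pi^m$ with
$m<n$, let $-w_j$ be a supergradient of $F_{m+1}$ at $\theta_j$. The family
$w$ is monotone and lies in $\lambda Z_{p_{m+1}}$. Let $\pi^{m+1}=\pi'$ be
given by~\eqref{eq:step}. Then $\Delta(\pi')\le15p_m\le p_{m+1}$. Moreover,
\[
 G_{m+1}(\theta_{\pi'})\le F_{m+1}(\theta_{\pi'})
 \le F_{m+1}(\theta_j)+\ip{w_j}{\theta_j-\theta_{\pi'}}
\]
for every $j$. Averaging with weights $\pi'_j$ and using~\eqref{eq:gaps}, we
get
\[
 \gamma_{m+1}(\pi')\le\tfrac83\,4^{n-m-1}\eta+\Gamma(\pi',w)
 \le11\cdot4^{n-m-1}\eta.
\]
This proves~\eqref{eq:induction}.

Finally, apply~\eqref{eq:step} to $\pi^n$ and the family $y$, which is
monotone by our assumption. We obtain $\pi'$ with $\Gamma(\pi',y)\le\eta/8$
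and $\Delta(\pi')\le15p_n$. Since $\Delta(\pi')\ge\pi'_j\log N-\log2$ for
each $j$, all the weights $\pi'_j$ are at most $1/2$. Therefore
\[
 \Gamma(\pi',y)\ge\frac\eta2\Big(1-\sum_j(\pi'_j)^2\Big)\ge\frac\eta4,
\]
a contradiction.
\end{proof}

\subsection{Verification of the criterion}

By~\eqref{eq:gaps}, the body $\frac\lambda4Z_{p_n}$ splits into at most $n+2$
classes of the form
\[
 \{y:\eta\le\eta_n(\theta(y))<2\eta\},\qquad
 \eta\in\{2^{-n-1}D,2^{-n}D,\ldots,D\}.
\]
In each class choose a maximal family $(y_i)$ such that
$\ip{\theta(y_i)-\theta(y_j)}{y_i-y_j}>\eta$ for $i\ne j$. By
Lemma~\ref{lem:separated}, it has at most $e^{32p_n}$ members. Let $\Cn_n$
consist of all the points $\theta(y_i)$, together with the $n$th term of a
fixed dense sequence in $T$. Then $|\Cn_n|\le e^{35p_n}$.

Let $y\in\frac\lambda4Z_{p_n}$ and $\theta=\theta(y)$. The class of $y$
contains a chosen point $y_i$ such that, with $c=\theta(y_i)$,
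\[
 \ip{\theta-c}{y-y_i}\le\eta\le\eta_n(c).
\]
Since $c$ is a maximizer for $y_i$,
\[
 \Phi_{n+1}(\theta)+\ip\theta y
 \le\Phi_{n+1}(c)+\ip cy+\ip{\theta-c}{y-y_i}
 \le\Phi_n(c)+\ip cy.
\]
The left side is the maximum of $\Phi_{n+1}(t)+\ip ty$ over $T$.
Thus~\eqref{eq:sandwich} holds with $Z^n=Z_{p_n}$ and with $\lambda/4$ in
place of $\lambda$. Lemma~\ref{lem:criterion}, with $B=2D$, proves
Proposition~\ref{prop:nets}. \qed

\section{Removing the dependence on the dimension}\label{sec:bootstrap}

The nets allow us to return from translations to overlaps.

\begin{lemma}\label{lem:SO}
Property $\mathrm S(\kappa)$ implies $\mathrm O(C\kappa^4)$.
\end{lemma}

\begin{proof}
Let $K\in\K_p$ and $\nu(L)\ge e^{-p}$. Let $b\in eZ_p$ be the barycenter of
$\nu_K$, and let $T$ be the polar of $\conv((K-b)\cup Z_p)$. For $x\in K$ and
$t\in T$,
\[
 h_T(x)\le1+h_T(b)\le1+e,\qquad |\ip tb|\le e.
\]
Testing~\eqref{eq:G} with $\nu_K$ shows that $G_0\le7$. Apply
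Proposition~\ref{prop:nets}. Every $c\in\Cn_0\subset T$ has
$\norm{X_c}_p\le1$, so we may include $\Cn_0$ in $U_0$ when
using~\eqref{eq:union}. With $M=C\kappa^2$, we obtain
$\nu\{h_T>M\}\le e^{-p}/2$. Hence $L'=L\cap\{h_T\le M\}$ has measure at least
$e^{-p}/2$. By the bipolar theorem, each $x\in L'$ belongs to $M(K-b)+Mw$ for
some $w\in Z_p$.

Let $z,a$ be given by $\mathrm S(\kappa)$ for $K$. A measure of relative
entropy at most $2p$ can only be concentrated on sets of $\nu$-measure at
least $e^{-2p}$. Applying this with $y=-w$ and using the symmetry of $\nu$,
we get
\[
 \nu\big(-a+w/\kappa-\kappa(K-z)\big)\ge e^{-2p}.
\]
For every $x'$ in this set, $w\in\kappa(x'+a)+\kappa^2(K-z)$. Consequently
$x\in\psi(x')+RK$, where
\[
 R=M(1+\kappa^2),\qquad \psi(x')=M\big(\kappa(x'+a)-b-\kappa^2z\big).
\]
The map $\psi$ does not depend on $x$. By Fubini's theorem,
\[
 \int\nu\big(L\cap(\psi(x')+RK)\big)\,d\nu(x')\ge\nu(L')e^{-2p}\ge e^{-4p},
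\]
which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:universal}
Properties $\mathrm O(C)$ and $\mathrm S(C)$ hold with a universal constant
$C$.
\end{proposition}

\begin{proof}
We first check that $\mathrm O(R)$ holds for some finite $R$. Constants with
subscript $\nu$ may depend on $\nu$ and $d$. The ball of radius $C_\nu p$
has measure at least $1-e^{-p}/2$. Let $K'$ and $L'$ be the intersections of
$K$ and $L$ with this ball. Each has measure at least $e^{-p}/2$. The density
of $\nu$ is bounded, so $\operatorname{vol}(K')\ge c_\nu e^{-p}$.

The function $x\mapsto\nu(L'\cap(x+K'))$ has integral
$\nu(L')\operatorname{vol}(K')$ and vanishes outside the ball of radius
$2C_\nu p$. Its supremum is therefore at least $c'_\nu p^{-d}e^{-2p}$, which
exceeds $e^{-4p}$ for $p\ge p_\nu$. For $p\le p_\nu$, the convex set $K'$ has
bounded diameter and volume bounded below, so it contains a ball of radius
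$r_\nu>0$. A translate of $R_\nu K$ then contains $L'$. This proves
$\mathrm O(R_\nu)$.

By Lemmas~\ref{lem:OS} and~\ref{lem:SO}, $\mathrm O(R)$ implies
$\mathrm O(C_1\sqrt R)$ with a universal $C_1\ge1$. The iterates of
$R\mapsto C_1\sqrt R$ converge to $C_1^2$. Hence $\mathrm O(2C_1^2)$ holds,
and Lemma~\ref{lem:OS} completes the proof.
\end{proof}

\section{Proof of the decomposition theorem}\label{sec:main}

Let $X$ now be an arbitrary centered log-concave vector. Let $X'$ be an
independent copy, let $g$ be an independent standard Gaussian vector, and put
\[
 \tilde X=X-X'+\sigma g,\qquad \sigma>0.
\]
Then $\tilde X$ is symmetric and log-concave. Its potential is smooth, with
Hessian at most $\sigma^{-2}I$. By Jensen's inequality,
$\norm{X_u}_q\le\lVert\tilde X_u\rVert_q$ for all $u$ and $q\ge1$.

If $b_X(T)=0$, then $X_u=0$ on $\spn(T-T)$, and we may take a dense sequence
in this space. Otherwise put $T'=\cconv(T-T)$ and choose $\sigma$ so small
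that $\E h_{T'}(\tilde X)\le D:=3b_X(T)$. Testing~\eqref{eq:G} with the law
of $\tilde X$ gives $G_0\le D$. Propositions~\ref{prop:nets}
and~\ref{prop:universal}, applied to $\tilde X$ and $T'$ with $p=1$, yield
\[
 T-T\subset\cconv\Big(\{0\}\cup2\Cn_0\cup\bigcup_nCDU_n\Big).
\]
All these points lie in $\spn(T-T)$. Since $T'$ is symmetric,
$\lVert\tilde X_c\rVert_1\le D$ for $c\in\Cn_0$. List the points of $2\Cn_0$,
$CDU_0$, $CDU_1$, and so on, in this order, adding zeros if the list is
finite. A point of $2\Cn_0$ receives a bounded index, and a point of $CDU_n$
receives an index $k$ with $\log(e+k)\le Cp_n$. By~\eqref{eq:moments}, the
resulting sequence satisfies~\eqref{eq:main}. This proves
Theorem~\ref{thm:main}. \qed

\medskip
To pass to signs, let $(\omega_i)$ be independent and uniform on $[-1,1]$.
For every convex function $\phi$ of finitely many coordinates, conditional
Jensen's inequality gives
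\begin{equation}\label{eq:signs}
 \E\phi(\eps/2)\le\E\phi(\omega)\le\E\phi(\eps).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:bernoulli}]
Let $E$ be the closed span of $T-T$, and write
$|u|_q=\lVert\sum_iu_i\eps_i\rVert_q$. These norms are equivalent to the
$\ell^2$ norm, hence weakly lower semicontinuous. Let $T_{(m)}$ be increasing
finite subsets of $T$ with dense union. The vector
$(\sum_it_i\omega_i)_{t\in T_{(m)}}$ is centered and log-concave. Apply
Theorem~\ref{thm:main} to it, with the coordinate vectors as index set.
By~\eqref{eq:signs}, we obtain $u_k^m\in E$ such that
\[
 T_{(m)}-T_{(m)}\subset\cconv\{\pm u_k^m:k\ge1\},\qquad
 |u_k^m|_{\log(e+k)}\le Cb(T).
\]
Pass to a subsequence along which $u_k^m$ converges weakly to some $u_k\in E$
for every $k$. The limits satisfy the same moment bounds.

Fix $s,t\in\bigcup_mT_{(m)}$. For large $m$, approximate $s-t$ within $1/m$
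by $\sum_k\alpha_k^mu_k^m$, where $\sum_k|\alpha_k^m|\le1$. Along a further
subsequence, $\alpha_k^m\to\alpha_k$ for every $k$. Lower semicontinuity
gives
\[
 \Big|s-t-\sum_{k<l}\alpha_ku_k\Big|_{\log(e+l)}\le Cb(T)\qquad(l\ge1).
\]
Thus $r=s-t-\sum_k\alpha_ku_k\in E$ satisfies $|r|_q\le Cb(T)$ for every $q$,
that is, $\norm r_1\le Cb(T)$. Interlace $(u_k)$ with an $\ell^2$-dense
sequence in $\{r\in E:\norm r_1\le Cb(T)\}$ and multiply all terms by two.
This gives the first assertion.

For~\eqref{eq:BL}, we use Hitczenko's estimate~\cite{Hit}: for $q\ge1$, every
$u\in\ell^2$ can be written as $u=a+w$ with
$\norm a_1+\sqrt q\norm w_2\le C|u|_q$. Write $u_k=a_k+w_k$ in this way with
$q=\log(e+k)$. The set $T_2'=\cconv\{\pm w_k\}$ is compact, and its Gaussian
width is at most $Cb(T)$ by a union bound. The majorizing measure
theorem~\cite{Tal} gives $\gamma_2(T_2')\le Cb(T)$. For any $t_0\in T$, the
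sets $T_1=\{x:\norm x_1\le Cb(T)\}$ and $T_2=t_0+T_2'$ then
satisfy~\eqref{eq:BL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domination}]
By~\eqref{eq:signs}, a Rademacher sum may be replaced by the log-concave
vector $2\sum_i\omega_ix_i$. So let $X$ be log-concave; we may assume
$\E\norm X>0$. Choose $\sigma$ with $\E\lVert\tilde X\rVert\le3\E\norm X$.
Apply Propositions~\ref{prop:nets} and~\ref{prop:universal} to $\tilde X$ and
the dual unit ball, with the given $p$ and $D=3\E\norm X$. We obtain
\[
 \norm Y\le\max_{c\in\Cn_0}|Y_c|+C\,\E\norm X\,\sup_n\max_{u\in U_n}|Y_u|.
\]
Since $|\Cn_0|\le e^{35p}$, the first term has $L^p$ norm at most
$e^{35}\sup_{\norm u_*\le1}\norm{Y_u}_p$. The supremum in the second term has
$L^p$ norm at most $C$ by~\eqref{eq:union}. This proves the first inequality.
The second follows because $\norm{Y_u}_p\le(\E\norm X^p)^{1/p}$ when
$\norm u_*\le1$.
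\end{proof}

\begin{remark}
Proposition~\ref{prop:nets} approximates each point of $T$ by a convex
combination of net points, not by a single one. It therefore does not bound
the covering numbers of $T$ in the distances $\norm{X_s-X_t}_p$. In
particular, we do not prove Lata{\l}a's Sudakov minoration
conjecture~\cite{LatSud} for general log-concave vectors.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{BL} W. Bednorz and R. Lata{\l}a, On the boundedness of Bernoulli
processes, \emph{Ann. of Math.} 180 (2014), 1167--1203.
\bibitem{BMM} W. Bednorz, R. Martynek and R. Meller, A short proof of the
Bernoulli decomposition theorem, arXiv:2609.21476.
\bibitem{BMMS} W. Bednorz, R. Martynek and R. Meller, Sudakov minoration for
unconditional log-concave vectors, arXiv:2609.31782.
\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H.
Vritsiou, \emph{Geometry of Isotropic Convex Bodies}, Amer. Math. Soc., 2014.
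\bibitem{Chernoff} P. R. Chernoff, Essential self-adjointness of powers of
generators of hyperbolic equations, \emph{J. Funct. Anal.} 12 (1973),
401--414.
\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, The (B)
conjecture for the Gaussian measure of dilates of symmetric convex sets and
related problems, \emph{J. Funct. Anal.} 214 (2004), 410--427.
\bibitem{CK} D. Cordero-Erausquin and B. Klartag, Moment measures,
\emph{J. Funct. Anal.} 268 (2015), 3834--3866.
\bibitem{Fathi} M. Fathi, Stein kernels and moment maps, \emph{Ann. Probab.}
47 (2019), 2172--2185.
\bibitem{Figalli} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its
Applications}, Eur. Math. Soc., 2017.
\bibitem{vH} R. van Handel, Chaining, interpolation and convexity II: the
contraction principle, \emph{Ann. Probab.} 46 (2018), 1764--1805.
\bibitem{Hit} P. Hitczenko, Domination inequality for martingale transforms
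of a Rademacher sequence, \emph{Israel J. Math.} 84 (1993), 161--178.
\bibitem{HW} X. Hu and H. Wang, Failure of convex-hull bounds under
log-convex tails, arXiv:2607.00538.
\bibitem{HWW} X. Hu, H. Wang and X. Wu, The decomposition theorem for
canonical processes with log-concave tails, arXiv:2609.24301.
\bibitem{Klartag} B. Klartag, Logarithmically-concave moment measures I, in
\emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116,
Springer, 2014, 231--260.
\bibitem{LatWeak} R. Lata{\l}a, On weak tail domination of random vectors,
\emph{Bull. Pol. Acad. Sci. Math.} 57 (2009), 75--80.
\bibitem{LatSud} R. Lata{\l}a, Sudakov-type minoration for log-concave
vectors, \emph{Studia Math.} 223 (2014), 251--274.
\bibitem{LatHull} R. Lata{\l}a, Bounding suprema of canonical processes via
convex hull, arXiv:2204.09463.
\bibitem{LT} R. Lata{\l}a and T. Tkocz, A note on suprema of canonical
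processes based on random variables with regular moments,
\emph{Electron. J. Probab.} 20 (2015).
\bibitem{LZ} J. Liu and I. Zadik, A Bayesian proof of the Bernoulli theorem,
arXiv:2608.11031.
\bibitem{LSX} Y. Liu, Q. Sun and G. Xiong, The centered logarithmic
Brunn--Minkowski inequality, arXiv:2610.10152.
\bibitem{OpenAI} OpenAI, The logarithmic Brunn--Minkowski conjecture,
preprint, September 23, 2026, \texttt{github.com/openai/math}.
\bibitem{Tal} M. Talagrand, \emph{Upper and Lower Bounds for Stochastic
Processes}, Springer, 2014.
\bibitem{Zhang} H. Zhang, Weak and strong moments of log-concave measures,
arXiv:2611.18867.
\end{thebibliography}

\end{document}
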